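\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bN}{\mathbf{N}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\title[Voronoi tessellations of the Brownian sphere]{First-passage percolation on Voronoi tessellations of the Brownian sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Voronoi cells of $n$ independent uniform points in the Brownian sphere. We prove that graph distances between the cells, and more generally first-passage percolation distances, are asymptotic to a deterministic multiple of $n^{1/4}$ times the Brownian distance. This holds almost surely, and uniformly down to distances of order $n^{-1/4+\delta}$.
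\end{abstract}

\maketitle

\section{Introduction}

Consider a locally finite set of points in a metric space, called \emph{nuclei}. The \emph{Voronoi cell} of a nucleus consists of the points that are at least as close to it as to any other nucleus. The \emph{Voronoi graph} joins two nuclei if their cells intersect. We give the cells independent weights, distributed like a random variable $\iota$. For distinct points $x,y$, we let $d(x,y)$ be the least total weight of a sequence of cells such that the first contains $x$, the last contains $y$, and consecutive cells intersect. We set $d(x,x)=0$. If $\iota=1$ and $x,y$ are distinct nuclei, then $d(x,y)-1$ is their distance in the Voronoi graph.

We determine the asymptotics of $d$ when the underlying space is the Brownian sphere $(\bM,D,\mu)$ of volume $1$, the scaling limit of uniform planar maps~\cite{LG13,Mi13}.

\begin{theorem}\label{te:main}
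Suppose that $\PP(\iota\ge1)=1$ and that all moments of $\iota$ are finite. Given $\bM$, let $X_1,X_2,\ldots$ be independent samples of $\mu$, and let $d_n$ be the distance associated to the nuclei $X_1,\ldots,X_n$. There is a constant $c\in(0,\infty)$, depending only on the law of $\iota$, such that for all $\eps,\delta,A>0$
\[
\PP\Big(\big|d_n(x,y)-c\,n^{1/4}D(x,y)\big|\le \eps\,n^{1/4}D(x,y)+n^{\delta}\text{ for all }x,y\in\bM\Big)=1-O(n^{-A}).
\]
\end{theorem}

The constant $c$ comes from subadditivity and is not explicit. Conditioning on the number of points yields the same statement for Poisson nuclei. Taking $\iota=1$, we obtain the scaling limit of the Voronoi graph.

\begin{corollary}\label{co:ghp}
Let $c_1$ be the constant for $\iota=1$. Equip the Voronoi graph of $X_1,\ldots,X_n$ with the uniform probability measure and with its graph distance divided by $c_1n^{1/4}$. Almost surely, it converges to $(\bM,D,\mu)$ in the Gromov--Hausdorff--Prokhorov sense.
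\end{corollary}

Gwynne, Miller and Sheffield~\cite{GMS} introduced the Poisson--Voronoi graph as an intrinsic discretization of a Brownian surface. They proved that simple random walk on it converges to Brownian motion up to a time change, so that the graph recovers the conformal structure of the surface. The distance appearing in their results is the one inherited from the surface. This leaves open whether the graph distance recovers the metric, which is the question we settle for the sphere and the plane. The volume estimates of~\cite{LG10} determine macroscopic graph distances up to a factor $n^{o(1)}$. We are not aware of earlier bounds within constant factors. For the related Liouville graph distance, subsequential limits were obtained in~\cite{DD}. The volumes of a fixed number of Voronoi cells were studied in~\cite{Ch,Gu}.

Our second result is a shape theorem in the Brownian plane~\cite{CLG14}. Its Euclidean counterpart is due to Vahidi-Asl and Wierman~\cite{VW}.

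\begin{theorem}\label{te:plane}
Let $\iota$ and $c$ be as in Theorem~\ref{te:main}. Let the nuclei form a Poisson process on the Brownian plane whose intensity is the volume measure. Write $D$ for the metric of the plane and $B_r$ for the ball of radius $r$ around its root. Then, in probability as $r\to\infty$,
\[
r^{-1}\sup_{x,y\in B_r}\big|d(x,y)-cD(x,y)\big|\to0 .
\]
\end{theorem}

We do not treat Brownian surfaces with a boundary.

The closest earlier work is that of Curien and Le Gall~\cite{CLG19} on local modifications of distances in random triangulations, which was extended to quadrangulations in~\cite{Le}. We take three ideas from~\cite{CLG19}. The time constant is defined in a lower half-plane with independent layers, coalescence of geodesics is used to pass from one starting point to all starting points, and re-rooting gives all pairs of points. Their layers come from Krikun's skeleton decomposition~\cite{Kr}. Ours come from the special Markov property of the Brownian snake. Closely related decompositions into slices and bands appear in~\cite{LG13,MS,MQ}.

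The main difficulty here is that $d_n$ is not comparable to $n^{1/4}D$ a priori, in either direction. Cells may be atypically large or small, and their sizes depend on the geometry that they discretize. In particular, it is not clear that $c>0$. We deal with this by a multi-scale renormalization of the kind used in percolation theory, which needs only the independence of the layers and a moment of order $4/3$ for their boundary lengths. We run it twice. The first run gives $c>0$ and a Lipschitz bound. The second run uses this bound and gives the sharp constant.

\subsection*{Notation}
A quantity is \emph{negligible in $L$} if it is $O(L^{-A})$ for every $A>0$ as $L\to\infty$. An event is negligible if its measure is. The letter $C$ denotes a finite positive constant that may depend on the law of $\iota$ and may change from line to line. All $\sigma$-fields are completed, so that events asserting the existence of a finite sequence of points are measurable.

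\section{Preliminaries}

\subsection{The Brownian sphere}

We use the conventions of~\cite[Sec.~2]{LG22} for the Brownian snake, and write $\bN$ for its excursion measure started from $0$. A snake trajectory of duration $\sigma$ codes a rooted real tree with continuous labels, which is explored by the times $x\in[0,\sigma]$. Under $\bN$ this tree is binary. We write $x\sim y$ if $x$ and $y$ code the same vertex, and $\ell(x)$ for the label of $x$. The \emph{depth} $h(x)\ge0$ is minus the smallest label on the ancestral line of $x$. Thus $\ell(x)\ge-h(x)$. We set $\Delta=-\min\ell$, and say that the trajectory \emph{reaches} $r$ if $\Delta\ge r$. We have
\begin{equation}\label{eq:hit}
\bN(\Delta\ge r)=\frac{3}{2r^2},\qquad \bN(\sigma\in\mathrm{d}s)=\frac{\mathrm{d}s}{2\sqrt{2\pi s^3}}.
\end{equation}
Brownian scaling, which multiplies labels by $r$ and durations by $r^4$, maps $\bN$ to $r^2\bN$.

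We view $[0,\sigma]$ as a circle. A \emph{label step} from $x$ to $y$ runs along one of the two arcs $I$ between them and has length $\ell(x)+\ell(y)-2\min_I\ell$. If $x\sim y$, there is also a \emph{tree step} from $x$ to $y$, of length $0$. A \emph{chain} is a finite succession of steps, and $D(x,y)$ is the infimum of the lengths of chains from $x$ to $y$. The quotient of $[0,\sigma]$ by $\{D=0\}$, with the image $\mu$ of Lebesgue measure, is the free Brownian sphere. Conditioning on $\sigma=1$ yields $\bM$. We mostly work with times rather than their classes, and call them points. We let $o=0$, and let $x_*$ be the point of minimal label. Then $D(o,x_*)=h(x_*)=\Delta$. We need the following known facts.
\begin{itemize}
\item[(P1)] The function $D$ is continuous and the quotient is a compact geodesic space. We have $D(x,y)=0$ if and only if $x\sim y$ or some label step from $x$ to $y$ has length $0$. See~\cite{LG07,LP}.
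\item[(P2)] Under $\bN$, the law of the metric measure space pointed at $(o,x_*)$ does not change if these points are replaced by two independent samples of $\mu/\sigma$. See~\cite[Prop.~3]{LG22}.
\item[(P3)] For each $0<\delta<1$ there is a random variable $V$ with finite moments of all orders, such that every ball of radius $r\le1$ in $\bM$ has volume between $V^{-1}r^{4+\delta}$ and $Vr^{4-\delta}$. The upper bound is~\cite[Cor.~6.2]{LG10}. The lower bound holds because $D(x,y)\le2\max_{[x,y]}\ell-2\min_{[x,y]}\ell$, and by Kolmogorov's criterion the H\"older constant of $\ell$ for any exponent less than $1/4$ has finite moments.
\end{itemize}
Packing balls along a geodesic shows that $\Delta\le2V+2$ when $\sigma=1$. By scaling and~\eqref{eq:hit}, it follows that
\begin{equation}\label{eq:small}
\bN(\Delta\ge L,\ \sigma\le L)\quad\text{is negligible in }L.
\end{equation}

The next observation is a form of the cactus bound~\cite[Prop.~3.1]{LG10}.

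\begin{lemma}\label{le:cactus}
The functions $\ell$ and $h$ are $1$-Lipschitz for $D$. If $h(x)<h(y)$, then $\ell(x)\le-h(y)+D(x,y)$.
\end{lemma}
\begin{proof}
The claim about $\ell$ is clear. Suppose that $h(x)<h(y)=a$. In a chain from $x$ to $y$, let $(x',y')$ be the first step with $h(y')\ge a$. It is a label step. The point $y'$ has an ancestor with label $-a$ that is not an ancestor of $x'$, and every arc between $x'$ and $y'$ visits this ancestor. Hence the step has length at least $\ell(x')+a$, and the chain has length at least $\ell(x)+a$. The claim about $h$ follows from $\ell(x)\ge-h(x)$.
\end{proof}

For $-\ell(x)\le v\le\Delta$, let $g_x(v)$ be the first point with label $-v$ that is met when going around the circle from $x$. This is the \emph{simple geodesic} from $x$ to $x_*$. Each ancestor of $g_x(v)$ is an ancestor of $x$ or is visited between $x$ and $g_x(v)$. Hence
\begin{equation}\label{eq:geo}
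D(g_x(v),g_x(v'))=|v-v'|,\qquad v\le h(g_x(v))\le\max(h(x),v).
\end{equation}

\subsection{Links and regular points}

Until the proof of Theorem~\ref{te:main}, the nuclei form a Poisson process $\Pi$ of unit intensity on the set of times, marked with independent weights.

Two points $x,y$ are \emph{linked} if they lie in a common cell. The \emph{cost} of the link is the least weight of such a cell, and so is at least $1$. The cost of a linked sequence $x_0,\ldots,x_k$ is the sum of the costs of its $k$ links. We let $d(x,y)$ be the least cost of a linked sequence from $x$ to $y$. If $D(x,y)>0$, this agrees with the definition in the introduction. A link is a \emph{$\rho$-link} if $D(x,\Pi)\le\rho$ and $D(y,\Pi)\le\rho$. In that case $D(x,y)\le2\rho$.

\begin{definition}
A point $x$ is \emph{$\rho$-regular} if $D(x,\Pi)\le\rho$, and if each $y$ with $D(x,y)\le\rho$ is joined to $x$ by a $\rho$-linked sequence of cost at most $\rho^5$ that stays within distance $\rho$ of $x$.
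\end{definition}

Following a geodesic of length $v$ whose points are $\rho$-regular therefore costs at most $\lceil v/\rho\rceil\rho^5$.

\begin{lemma}\label{le:reg}
Under $\bN$, the event that $\max(\sigma,\Delta)\ge\rho^4$ and some point is not $\rho$-regular is negligible in $\rho$.
\end{lemma}
\begin{proof}
We have $\bN(\sigma>\rho^K)=O(\rho^{-K/2})$. By~\eqref{eq:small} it hence suffices to work on $\{\rho^4\le\sigma\le\rho^K\}$ for an arbitrary fixed $K>4$. Apply (P3) with $\delta=1/(4K)$, and discard the negligible event $\{V>\rho^{1/16}\}$. By scaling, for large $\rho$ all balls of radius $\rho/4$ have volume at least $\rho^3$, and all balls of radius $3\rho$ have volume at most $\rho^{17/4}$. A maximal $\rho/2$-separated set has at most $\rho^K$ elements. Outside of a negligible event, each of them has a nucleus within distance $\rho/2$ and at most $\rho^{9/2}$ nuclei within distance $3\rho$, and all weights are at most $\rho^{1/2}$.

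Then $D(x,\Pi)\le\rho$ for all $x$. A geodesic of length at most $\rho$ from $x$ to $y$ meets only cells whose nuclei are within distance $2\rho$ of $x$. These closed cells cover the geodesic and have total weight at most $\rho^5$. By connectedness, some sequence of distinct such cells leads from $x$ to $y$, with consecutive cells meeting on the geodesic.
\end{proof}

\subsection{Exit measures}

Let $a>0$. The \emph{excursions below $-a$} of a trajectory are the subtrajectories that branch off at the vertices where an ancestral line first hits $-a$. We shift their labels so that they start from $0$. Removing them yields the \emph{truncation} at depth $a$. The exit local time at $-a$ is a continuous nondecreasing function of time that is determined by the truncation. Its total mass $Z_a$ is the exit measure, and $\{Z_a>0\}=\{\Delta>a\}$ almost everywhere. The \emph{position} of an excursion is the value of the exit local time during that excursion. Let $\cF_a$ be generated by the truncation together with the nuclei and weights that it carries.
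\begin{itemize}
\item[(P4)] Under $\bN$ and given $\cF_a$, the excursions below $-a$ and their positions form a Poisson process with intensity $\mathbf{1}_{[0,Z_a]}(t)\,\mathrm{d}t\otimes\bN$. This is the special Markov property~\cite[Appendix]{LG18}. Moreover, $\bN(1-e^{-uZ_a})=(u^{-1/2}+a\sqrt{2/3})^{-2}$ for $u>0$, see~\cite{CLG16}.
\end{itemize}
The excursions carry independent Poisson nuclei and weights. Expanding at $u=0$ gives $\bN(Z_a)=1$, and shows that $\bN(e^{-uZ_1}-1+uZ_1)$ has order $u^{3/2}$. Hence $Z_1$ is unbounded and $\bN(Z_1>s)=O(s^{-3/2})$. In particular,
\begin{equation}\label{eq:moment}
\bN(Z_1^{4/3})<\infty.
\end{equation}

\begin{lemma}\label{le:thin}
For $R\ge1$ and integers $i,k\ge1$,
\[
\bN\big(\#\{j\ge1: 0<Z_{jR}\le i^2R^2\}>ik\big)\le\tfrac32(1-e^{-3/2})^k.
\]
\end{lemma}
\begin{proof}
Select such indices $j$ greedily, each at least $i$ larger than the previous one. On the event in question we find $k+1$ of them. At a selected index $j$, by (P4) and~\eqref{eq:hit}, with conditional probability at least $e^{-3/2}$ no excursion below $-jR$ reaches $iR$. In that case no further index is selected. Finally, $\bN(Z_R>0)\le3/2$.
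\end{proof}

\section{The lower half-plane}

\subsection{Construction and layers}

We use a continuous version of the lower half-plane triangulation of~\cite{CLG19}. Let $(t_i,\omega_i)_i$ be a Poisson process with intensity $\mathrm{d}t\otimes\bN$, where $t$ ranges over $\mathbb{R}$. Concatenate the time intervals of the excursions $\omega_i$ in the order of their positions $t_i$, and add nuclei and weights as before. The points of the \emph{lower half-plane} $\cH$ are the times of positive depth. A point $x$ of $\omega_i$ has position $t(x)=t_i$. A label step runs along the interval between its endpoints, and a tree step stays within one excursion. Chains, $D$, links and regular points are defined as in the sphere.

Lemma~\ref{le:cactus} holds in $\cH$ with the same proof, and so does~\eqref{eq:geo} for $v,v'>0$. For $u\in\mathbb{R}$ and $v>0$, we let $\gamma_u(v)$ be the first point with position larger than $u$ and label $-v$. Then $\gamma_u$ is a geodesic and $h(\gamma_u(v))=v$. The law of $\cH$ is invariant under shifts of the positions.

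For $a>0$, let $\varphi_a$ be the nondecreasing pure jump function with $\varphi_a(0)=0$ that jumps by $Z_a(\omega_i)$ at $t_i$. It is a two-sided subordinator. By $\bN(Z_a)=1$, scaling, \eqref{eq:moment} and Minkowski's inequality,
\begin{equation}\label{eq:phi}
\EE[\varphi_a(W)]=W,\qquad \EE[\varphi_a(W)^{4/3}]\le CW^{4/3}\qquad\text{for }W\ge a^2.
\end{equation}
The exit local time of a time of $\omega_i$ is now understood to be $\varphi_a(t_i-)$ plus its exit local time within $\omega_i$. With these positions, the excursions below $-a$ form a half-plane $\cH^a$. Let $\cF_a$ be generated by the $t_i$ and the truncated $\omega_i$, with their nuclei and weights. By (P4), $\cH^a$ is distributed like $\cH$ and independent of $\cF_a$. Its points are the points of $\cH$ with $h>a$, and their depth in $\cH^a$ is $h-a$. We set $\cH^0=\cH$.

Write $\gamma^a_u$ for the geodesics of $\cH^a$. Then $\gamma_0^a(v)=\gamma_0(a+v)$. If $h(x)<a$ and $u$ is the exit local time of $x$, then
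\begin{equation}\label{eq:cont}
g_x(a+v)=\gamma^a_u(v),\qquad v>0,
\end{equation}
unless $u$ is the position of an excursion of $\cH^a$. This exception has probability zero if $x$ is $\cF_a$-measurable. For arbitrary $x$ and $v_0>0$, Equation~\eqref{eq:cont} holds for all $v\ge v_0$, possibly after decreasing $u$ by a sufficiently small amount.

\begin{lemma}\label{le:local}
Let $a>0$.
\begin{enumerate}
\item Distances in $\cH^a$ are at least as large as in $\cH$. If $h(x)>a$, then the open ball of radius $h(x)-a$ around $x$, and the distances from $x$ to its points, are the same in $\cH$ and in $\cH^a$.
\item If $h(x)<a$, then the open ball of radius $a-h(x)$ around $x$, and the distances from $x$ to its points, are determined by the truncation at depth $a$. This also holds in the sphere.
\end{enumerate}
\end{lemma}
\begin{proof}
Times outside of the excursions below $-a$ have labels at least $-a$, and these excursions start and end with label $-a$. So the steps between points of $\cH^a$, and their lengths, are the same in both spaces. By Lemma~\ref{le:cactus}, a chain from $x$ of length less than $h(x)-a$ stays in $\cH^a$. This proves (1).

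A chain from $x$ of length less than $a-h(x)$ stays at depth less than $a$. Since $\ell(x)\ge-h(x)$, it uses only arcs on which $\ell>-a$. Chains with these two properties are not affected by the truncation.
\end{proof}

Thus, for points whose depths differ from $a$ by at least $3\rho$, the following can be decided on their own side of depth $a$: being $\rho$-linked, the cost of a $\rho$-link, being at distance at most $2\rho$, and being $\rho$-regular. We use this without further mention.

\subsection{Horizontal distances}

We call an interval $J\subset\mathbb{R}$ an \emph{$r$-barrier} if it contains the position of an excursion reaching $3r$, and if no chain of length at most $r$ that starts at depth at most $r$ visits positions on both sides of $J$. The following estimate plays the role of~\cite[Prop.~15]{CLG19}.

\begin{lemma}\label{le:barrier}
For all $r,\lambda>0$, a given interval of length at least $\lambda r^2$ is an $r$-barrier with probability at least $1-Ce^{-\lambda/C}$.
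\end{lemma}
\begin{proof}
Let $G$ be the event that at least three excursions with positions in $[0,1]$ reach $3$. Let $\omega',\omega'',\omega'''$ be the first three. Let $A'$ and $A'''$ be the compact sets of times of $\omega'$ and $\omega'''$ with label at least $-2$. Let $\Lambda$ be the infimum of the lengths of chains from $A'$ to $A'''$ whose points all have positions in $[0,1]$.

We claim that $\Lambda>0$ almost surely on $G$. By (P4) we may realize the excursions with positions in $[0,2]$ as excursions below $-1$ under $\bN(\,\cdot\mid Z_1>2)$. We may also condition on the independent event that an excursion with position in $(1,2]$ reaches $3$. Let $x\in A'$ and $y\in A'''$. Both arcs between $x$ and $y$ contain an excursion reaching $3$, so both label steps have positive length. If $x\sim y$, then $\omega'$ and $\omega'''$ would branch off at the same vertex, and hence so would $\omega''$. This is impossible in a binary tree. By (P1) and compactness, $A'$ and $A'''$ are at positive distance in the sphere. This distance is at most $\Lambda$, which proves the claim.

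Choose $0<\theta\le1$ with $\PP(G,\Lambda>\theta)>0$, and suppose that this event holds. A chain of length at most $\theta$ that starts at depth at most $\theta$ has labels at least $-2$. Hence none of its steps can pass over an entire excursion reaching $3$. If it visited both sides of $[0,1]$, it would contain a subchain between $A'$ and $A'''$ with positions in $[0,1]$. This contradicts $\Lambda>\theta$, so $[0,1]$ is a $\theta$-barrier.

By scaling, an interval of length $r^2/\theta^2$ is an $r$-barrier on an event of fixed positive probability that depends only on its own excursions. These events are independent for disjoint intervals, and an interval containing a barrier is a barrier.
\end{proof}

\subsection{Comparison with the sphere}

We work under $\bN$ on $\{Z_a>0\}$. Let $u\in[0,Z_a]$ be $\cF_a$-measurable. Subtract $u$ from the positions of the excursions below $-a$, and reduce them modulo $Z_a$ to $[-Z_a/2,Z_a/2)$. Fill the rest of the line with independent excursions. Given $\cF_a$, the resulting half-plane $\cH^{a,u}$ is distributed like $\cH$. Its points with positions in $[-Z_a/2,Z_a/2)$ are the points of the sphere with $h>a$. We call them \emph{shared}.

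In a half-plane, we let $U(r)$ be the set of points at distance less than $r$ from some point $x$ with $|t(x)|\le r^2$ and depth at most $r$.

\begin{lemma}\label{le:comp}
Let $r,\lambda>0$. On $\{Z_a\ge\lambda r^2\}$, the following holds with conditional probability at least $1-Ce^{-\lambda/C}$ given $\cF_a$. Each point $x$ of the set $U(r)$ of $\cH^{a,u}$ is shared. Moreover, if $x$ has depth $s$ in $\cH^{a,u}$, then the open ball of radius $s$ around $x$, and the distances from $x$ to its points, are the same in $\cH^{a,u}$ and in the sphere.
\end{lemma}
\begin{proof}
We may assume $\lambda>5$. Place three consecutive intervals of length $\lambda r^2/10$ on each side of $[-r^2,r^2]$. They lie in the shared range. By Lemma~\ref{le:barrier} we may assume that all six are $2r$-barriers. A point $x\in U(r)$ then does not lie beyond the first barrier on either side, and it has depth $s<2r$. A chain of $\cH^{a,u}$ from $x$ of length less than $s$ does not go beyond the second barrier. Hence it is also a chain of the sphere, with the same length.

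Conversely, consider a chain of the sphere from $x$ of length less than $s$. By Lemma~\ref{le:cactus} its points are shared. Suppose that it is a chain of $\cH^{a,u}$ up to some point $x'$. Then $x'$ lies between the two outermost barriers, and its label in $\cH^{a,u}$ is at least $-4r$. A label step from $x'$ along an arc through the cut at $\pm Z_a/2$ would pass over one of these barriers, and hence over the label $-6r$. Its length would be at least $2r>s$. So the next step is a step of $\cH^{a,u}$ as well, and the claim follows by induction.
\end{proof}

\begin{proposition}\label{pro:reg}
For each fixed $K$, the event that some point of the set $U(\rho^K)$ of $\cH$ has depth at least $3\rho$ and is not $\rho$-regular is negligible in $\rho$.
\end{proposition}
\begin{proof}
We may assume $K\ge4$. Set $r=2\rho^K$ and $a=r\sqrt\rho$, and realize $\cH$ as $\cH^{a,0}$ under $\bN(\,\cdot\mid Z_a\ge a^2)$. By scaling, the conditioning event has measure $a^{-2}\bN(Z_1\ge1)$. It implies $\Delta\ge\rho^4$. Hence, outside of a negligible event, all points of the sphere are $\rho$-regular by Lemma~\ref{le:reg}, and the conclusion of Lemma~\ref{le:comp} holds with $\lambda=\rho$. Regularity of a point $x$ as in the statement involves only distances at most $\rho$ from points within distance $\rho$ of $x$. These points lie in $U(r)$ and have depth at least $2\rho$. So $x$ is $\rho$-regular in $\cH$.
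\end{proof}

By~\eqref{eq:hit}, outside of a negligible event all points $\gamma_u(v)$ with $|u|,v\le\rho^K$ lie in $U(\rho^{K+1})$. Hence Proposition~\ref{pro:reg} applies to those with $v\ge3\rho$.

\section{First-passage percolation on the lower half-plane}

\subsection{The time constant}

Let $R$ be large and $\rho=R^{1/20}$. Consider the $\rho$-linked sequences with depths in $[3\rho,R-3\rho]$ that start at $\gamma_0(10\rho)$ and end at a nucleus with label at most $-R+20\rho$. We let $T_R$ be the minimum of $R^2$ and the least cost of such a sequence. Balls contain finitely many nuclei by Lemma~\ref{le:barrier}. So if $T_R<R^2$, the least cost is attained, and we call the leftmost nucleus attaining it the \emph{endpoint}. Both $T_R$ and the endpoint are $\cF_R$-measurable.

Suppose that a $\rho$-linked sequence of $\rho$-regular points starts at $\gamma_0(10\rho)$, stays at depth at least $3\rho$, attains depth at least $R-10\rho$, and has cost $Q$. Then
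\begin{equation}\label{eq:stop}
T_R\le Q+\rho^5.
\end{equation}
Indeed, stop the sequence just before its depth is at least $R-10\rho$ for the first time. By Lemma~\ref{le:cactus} the current label is at most $-R+12\rho$, and by regularity we may continue to a nearest nucleus. Applying~\eqref{eq:stop} to a sequence that follows $\gamma_0$, we see from Proposition~\ref{pro:reg} that $\PP(T_R=R^2)$ is negligible in $R$.

The next statement corresponds to~\cite[Prop.~18]{CLG19}. Cells straddle the layers, so subadditivity holds only up to an error term, as in~\cite{Ha}.

\begin{proposition}\label{pro:time}
There is a constant $c\in[0,\infty)$ such that $T_R/R\to c$ in probability. For each $\eps>0$, the probability $\PP(T_R>(c+\eps)R)$ is negligible in $R$.
\end{proposition}
\begin{proof}
Let $R^2\le S\le R^4$, $\rho'=S^{1/20}$ and $k=\lceil S/R\rceil$. Set $\cH_1=\cH^{10\rho'}$. Given $\cH_j$, let $T^{(j)}$ be its variable $T_R$. Let $z_j$ be the endpoint and $u_j$ the exit local time of $z_j$ at $-R$, with $u_j=0$ if $T^{(j)}=R^2$. Let $\cH_{j+1}$ be $(\cH_j)^R$ with positions shifted by $-u_j$. The shift is determined by the truncation of $\cH_j$ at depth $R$. Hence $T^{(1)},T^{(2)},\ldots$ are independent copies of $T_R$.

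Outside of an event negligible in $R$, we have $T^{(j)}<R^2$ for all $j\le k$, and all points of $\cH$ with depth at least $3\rho'$ within distance $R^7$ of $\gamma_0(10\rho')$ are both $\rho$-regular and $\rho'$-regular. We then build a sequence from $\gamma_0(10\rho')$ as follows. First follow $\gamma_0$ for a length $10\rho$, up to the starting point of $T^{(1)}$. Then, for $j=1,\ldots,k$, take an optimal sequence for $T^{(j)}$ and follow $g_{z_j}$ for a length at most $30\rho$. By~\eqref{eq:cont} this leads to the starting point of $T^{(j+1)}$.

Each of these pieces has diameter at most $R^3$, so we stay among regular points. The sequence stays at depth at least $9\rho'$ and passes depth $S$. By~\eqref{eq:stop}, for large $R$,
\begin{equation}\label{eq:sub}
T_S\le\sum_{j=1}^kT^{(j)}+40k\rho^5+S^{1/4}\le\sum_{j=1}^k\big(T^{(j)}+R^{1/2}\big).
\end{equation}

Set $e(R)=\EE[T_R]/R<\infty$. Since $T_S\le R^8$ on the exceptional event, we get
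\[
e(S)\le(1+R^{-1})\big(e(R)+2R^{-1/2}\big),\qquad R^2\le S\le R^4.
\]
Any $S\ge R^2$ is obtained from a number in $[R^2,R^4]$ by repeated squaring. Iterating the inequality gives $e(S)\le(1+CR^{-1})(e(R)+CR^{-1/2})$ for all $S\ge R^2$. Hence $\limsup e$ is finite and at most $\liminf e$. We let $c$ be the limit.

Now take $S=R^4$ in~\eqref{eq:sub}. As $0\le T^{(j)}\le R^2$, Hoeffding's inequality shows that the sum exceeds its mean by $\eps S/2$ with probability at most $e^{-\eps^2R/C}$. This proves the second claim. Together with $T_S\le S^2$ it yields $\EE[(T_S/S-c)_+]\to0$. Since also $\EE[T_S/S]\to c$, it follows that $T_S/S\to c$ in $L^1$.
\end{proof}

\subsection{Costs along simple geodesics}

The bound given by regularity loses a small power of $R$. We need a linear bound, simultaneously for many geodesics.

\begin{lemma}\label{le:geo}
Fix $0<\eta<1/2$ and let $R^{1/30}\le\rho\le R^{1/20}$. The following holds with probability at least $1-C\eta-o(1)$ as $R\to\infty$. For all $|u|\le R^2/\eta$ and $10\rho\le v\le\eta R$, the points $\gamma_u(10\rho)$ and $\gamma_u(v)$ are joined by a $\rho$-linked sequence of cost at most $C\eta^{3/4}R$ that stays within distance $\rho$ of $\gamma_u([10\rho,v])$.
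\end{lemma}
\begin{proof}
For $y$ within distance $1$ of $\gamma_u(v)$, consider the least cost of a $\rho$-linked sequence from $\gamma_u(v)$ to $y$ that stays within distance $\rho$ of $\gamma_u(v)$. Let $\xi_u(v)$ be the supremum of these costs, truncated at $\rho^5$. By Proposition~\ref{pro:reg}, with probability $1-o(1)$ the truncation has no effect for any $|u|\le R^2/\eta$ and $10\rho\le v\le R$.

Let $v\ge10\rho$ and $1\le r\le\rho$. Then $\gamma_0(v)=\gamma_0^{v-10r}(10r)$. Proposition~\ref{pro:reg}, applied to $\cH^{v-10r}$ with parameter $r$, shows that $\PP(\xi_0(v)>r^5)$ is negligible in $r$, uniformly in $v$ and $\rho$. By shift invariance, $\EE[\xi_u(v)^{32}]\le C$ for all $u$.

Consider the integers $j\ge0$ for which $v_j=10\rho\,2^j$ is at most $\eta R$. Set
\[
s_j=R/v_j\ge1/\eta,\qquad \Xi_j(u)=\sum_{0\le i\le v_j}\xi_u(v_j+i).
\]
Minkowski's and Markov's inequalities yield $\PP(\Xi_j(u)>v_js_j^{1/4})\le Cs_j^{-8}$.

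The variable $\Xi_j(u)$ depends on $u$ only through the first excursion to the right of $u$ that reaches $v_j$. Since $R^2/\eta\le s_j^3v_j^2$, we may cover $[-R^2/\eta,R^2/\eta]$ by at most $Cs_j^7$ intervals of length $v_j^2s_j^{-4}$. By~\eqref{eq:hit}, with probability at least $1-C/s_j$ none of them contains the positions of two excursions reaching $v_j$. In that case each $\Xi_j(u)$ equals its value at an endpoint of one of the intervals. Hence $\sup_u\Xi_j(u)\le v_js_j^{1/4}=Rs_j^{-3/4}$ with probability at least $1-C/s_j$. We conclude by summing over $j$, using $\sum_js_j^{-1}\le2\eta$ and $\sum_js_j^{-3/4}\le C\eta^{3/4}$.
\end{proof}

\subsection{Crossings of a layer}

\begin{definition}
Let $m\ge1$ be an integer and $5\rho\le b\le R/4$. A \emph{$(\rho,m)$-path} is a $\rho$-linked sequence $x_0,\ldots,x_k$ with $D(x_i,x_j)\le2\rho$ whenever $|i-j|\le m$. It is an \emph{$(R,b)$-crossing} if $h(x_0)\le b$, $h(x_k)\ge R-b$, and $b<h(x_j)<R-b$ for $0<j<k$. We let $q_{\rho,m}(R,b,Q)$ be the probability that $\cH$ contains such a crossing with $t(x_0)\in[0,R^2]$ and cost at most $Q$.
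\end{definition}

Every $\rho$-linked sequence is a $(\rho,1)$-path. A $(\rho,m)$-path of cost at most $Q$ has at most $Q$ links, so
\begin{equation}\label{eq:diam}
D(x_0,x_j)\le2\rho\lceil Q/m\rceil\quad\text{for all }j.
\end{equation}
The depths of a crossing lie in $[3\rho,R-3\rho]$. Hence the event defining $q_{\rho,m}(R,b,Q)$ belongs to $\cF_R$.

We define a \emph{crossing of layer $j$} in the same way, with $h-jR$ in place of $h$. Any $(\rho,m)$-path from depth at most $jR$ to depth at least $(j+1)R$ contains one. To find it, stop at the first point with depth at least $(j+1)R-b$, and start at the last earlier point with depth at most $jR+b$. Crossings of different layers have no link in common.

We now pass from one starting point to all starting points. As in~\cite[Prop.~19]{CLG19}, this relies on coalescence of geodesics.

\begin{proposition}\label{pro:base}
If $0<\eps<c$, then $q_{\sqrt R,1}(R,5\sqrt R,(c-\eps)R)\to0$ as $R\to\infty$.
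\end{proposition}
\begin{proof}
Set $b=5\sqrt R$, $a=2b$, $S=R-b$ and $\rho=S^{1/20}$. Fix small $\eta,\delta>0$, and let $G=\delta R^2\mathbb{Z}\cap[-R^2,2R^2]$. We call an excursion of $\cH$ or of $\cH^a$ \emph{deep} if it contains a point whose depth in $\cH$ is $\eta R$. Consider the following events.
\begin{itemize}
\item[(a)] All points of $U(R^2)$ with depth at least $3\rho$ are $\rho$-regular.
\item[(b)] The conclusion of Lemma~\ref{le:geo} holds in $\cH$ and in $\cH^a$, and $\varphi_a(R^2)\le R^2/\eta$.
\item[(c)] Some deep excursion of $\cH$ has its position in $(R^2,2R^2]$. Each deep excursion of $\cH$ with position in $[0,2R^2]$ is the first deep one to the right of some $u\in G$.
\item[(d)] Each deep excursion of $\cH$ with position in $[0,2R^2]$ contains exactly one deep excursion of $\cH^a$.
\item[(e)] For each $u\in G$, the variable $T_S$ defined with $\gamma_u$ in place of $\gamma_0$ is at least $(c-\eps/2)R$.
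\end{itemize}
By Propositions~\ref{pro:reg} and~\ref{pro:time}, the events (a) and (e) have probability $1-o(1)$. By Lemma~\ref{le:geo} and~\eqref{eq:phi}, the event (b) has probability at least $1-C\eta-o(1)$. The positions of the deep excursions of $\cH$, divided by $R^2$, form a Poisson process of rate $3/(2\eta^2)$. So (c) has probability at least $1-C\eta$ if $\delta$ is small enough in terms of $\eta$. As for (d), the expected number of deep excursions of $\cH$ with position in $[0,2R^2]$ is $3/\eta^2$. Each contains at least one deep excursion of $\cH^a$. By~\eqref{eq:phi}, the expected total number that they contain is $3R^2/(\eta R-a)^2=3/\eta^2+o(1)$. Hence (d) has probability $1-o(1)$.

Suppose that (a)--(e) hold, and that $x_0,\ldots,x_k$ is a crossing as in the statement. By~\eqref{eq:diam} it has diameter $O(R^{3/2})$. Hence it lies in $U(R^2)$, as will all other points used below. By (a) it is $\rho$-linked. Since $h(x_0)\le b<h(x_1)$, Lemma~\ref{le:cactus} gives $\ell(x_0)\le-b+2\rho$. So following $g_{x_0}$ from $x_0$ to $g_{x_0}(a+10\rho)$ costs $O(b\rho^4)=o(R)$. From there on, $g_{x_0}$ agrees with some $\gamma^a_{u'}$ with $|u'|\le R^2/\eta$, by~\eqref{eq:cont} and the remark following it. By (b), we may thus join $x_0$ to $y=g_{x_0}(\eta R)$ at cost at most $C\eta^{3/4}R+o(R)$.

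The point $y$ is the first point with label $-\eta R$ in a deep excursion of $\cH^a$. By (c), the excursion of $\cH$ containing $y$ has its position in $[0,2R^2]$. By (d), $y$ is also the first point with that label in this excursion of $\cH$. By (c) again, $y=\gamma_u(\eta R)$ for some $u\in G$.

Now go from $\gamma_u(10\rho)$ to $y$ using (b), then from $y$ to $x_0$, and then along the crossing. This sequence stays at depth at least $3\rho$ and attains depth at least $S$. By (e) and~\eqref{eq:stop},
\[
(c-\eps/2)R\le C\eta^{3/4}R+o(R)+(c-\eps)R.
\]
This is false if $\eta$ is small and $R$ is large. So the upper limit of the probability in the statement is at most $C\eta$ for all small $\eta$.
\end{proof}

\section{Renormalization}

We call $(\rho,m,R,b,Q,M)$ \emph{admissible} if $m,M$ are positive integers, $R\ge1$, and
\[
5\rho\le b\le R/4,\qquad 2\rho\lceil Q/m\rceil\le MR,\qquad q_{\rho,m}(R,b,Q)\le M^{-100}.
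\]

\begin{lemma}\label{le:step}
If $(\rho,m,R,b,Q,M)$ is admissible and $M$ exceeds an absolute constant, then
\[
q_{\rho,m}\big(MR,R,(M-40)Q\big)\le M^{-115}.
\]
\end{lemma}
\begin{proof}
Consider an $(MR,R)$-crossing of cost at most $(M-40)Q$ that starts at a position in $[0,M^2R^2]$. By~\eqref{eq:diam} it stays within distance $M^2R$ of its start. Let $W=5M^5R^2$. By Lemma~\ref{le:barrier} with $r=2M^2R$ and $\lambda=M$, outside of an event of probability $Ce^{-M/C}$ all such crossings have their positions in $[-W,W]$.

By~\eqref{eq:phi} and Markov's inequality, outside of an event of probability $CM\cdot M^{-120}$ we have $|\varphi_{jR}(\pm W)|\le M^{90}W$ for all $1\le j\le M$.

The crossing contains a crossing of each of the layers $1,\ldots,M-2$ of thickness $R$. At least $30$ of these cost at most $Q$. So at least $30$ of the events
\[
E_j=\{\cH^{jR}\text{ has an $(R,b)$-crossing of cost at most $Q$ with }|t(x_0)|\le M^{90}W\}
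\]
occur, where positions refer to $\cH^{jR}$. The event $E_j$ belongs to $\cF_{(j+1)R}$ and is independent of $\cF_{jR}$. Hence the $E_j$ are independent. By shift invariance, $\PP(E_j)\le10M^{95}M^{-100}$. The probability in the statement is therefore at most
\[
Ce^{-M/C}+CM^{-119}+(10M^{-4})^{30}.\qedhere
\]
\end{proof}

We will iterate this lemma along the sequences
\begin{equation}\label{eq:rec}
M_{k+1}=\lfloor M_k^{11/10}\rfloor,\quad R_{k+1}=M_kR_k,\quad b_{k+1}=R_k,\quad Q_{k+1}=(M_k-40)Q_k.
\end{equation}
If $M_0$ is large, then $2M_k^{-115}\le M_{k+1}^{-100}$, and by induction
\begin{equation}\label{eq:recb}
R_k\le M_k^{20}R_0,\qquad \pi(M_0)\frac{Q_0}{R_0}\le\frac{Q_k}{R_k}\le\frac{Q_0}{R_0}.
\end{equation}
Here $\pi(M_0)=\prod_{k\ge0}(1-40/M_k)$ is positive and tends to $1$ as $M_0\to\infty$.

\begin{proposition}\label{pro:first}
Let $M_0$ be large enough, $R_0=M_0^2$, $b_0=5M_0$ and $Q_0=1$. Then $(M_k,1,R_k,b_k,Q_k,M_k)$ is admissible for all $k\ge0$.
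\end{proposition}
\begin{proof}
By induction $M_k^2\le R_k\le M_k^{22}$. The first two conditions of admissibility follow from this and from $Q_k\le R_k/R_0$. The third is trivial for $k=0$, since a single $M_0$-link is too short to be a crossing.

Suppose that it holds for $k$. By Lemma~\ref{le:step}, $q_{M_k,1}(R_{k+1},b_{k+1},Q_{k+1})\le M_k^{-115}$. A crossing counted by $q_{M_{k+1},1}(R_{k+1},b_{k+1},Q_{k+1})$ has depths at least $3M_k$, and by~\eqref{eq:diam} it lies in $U(M_k^{30})$. By Proposition~\ref{pro:reg}, outside of an event of probability $M_k^{-115}$ all such crossings consist of $M_k$-links. Hence $q_{M_{k+1},1}(R_{k+1},b_{k+1},Q_{k+1})\le2M_k^{-115}\le M_{k+1}^{-100}$.
\end{proof}

\section{First-passage percolation on the Brownian sphere}

\subsection{The distance between the distinguished points}

\begin{proposition}\label{pro:upper}
For each $\eps>0$, $\bN\big(L\le\Delta\le2L,\ d(o,x_*)>(c+2\eps)\Delta\big)$ is negligible in $L$.
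\end{proposition}
\begin{proof}
Let $R=L^{1/10}$ and $\rho=R^{1/20}$. Starting from $z_0=o$, we define points $y_j,z_j$ for all $j\ge1$ with $\Delta>jR+10\rho$. The point $z_{j-1}$ will have depth less than $jR$. It will be determined by $\cF_{jR}$ and the auxiliary excursions sampled at earlier stages.

Set $y_j=g_{z_{j-1}}(jR+10\rho)$, and let $u_j$ be the exit local time of $z_{j-1}$ at $-jR$. Form $\cH^{jR,u_j}$ with fresh auxiliary excursions. If $Z_{jR}>R^8$, and this half-plane has $T_R<R^2$ with a shared endpoint, we let $z_j$ be that endpoint. Otherwise we set $z_j=y_j$.

Suppose that $Z_{jR}>R^8$. Except with conditional probability negligible in $R$, the half-plane satisfies $T_R\le(c+\eps)R$ and $t(\gamma_0(10\rho))\le R^6$, as well as the conclusion of Lemma~\ref{le:comp} with $r=R^3$ and $\lambda=R^2$. Then $\gamma_0(10\rho)=y_j$. An optimal sequence for $T_R$ has diameter at most $2\rho R^2<R^3$, so it lies in $U(R^3)$ and is a linked sequence of the sphere with the same cost. Hence
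\begin{equation}\label{eq:goodlayer}
d(y_j,z_j)\le(c+\eps)R,\qquad D(z_j,y_{j+1})\le30\rho,
\end{equation}
the latter provided that $y_{j+1}$ is defined. We have $\bN(Z_R>0)\le3/2$, and only indices $j\le2L/R$ matter. So outside of a negligible event, \eqref{eq:goodlayer} holds whenever $Z_{jR}>R^8$.

By Lemmas~\ref{le:thin} and~\ref{le:reg} we may also assume that there are at most $2R^4$ other indices, and that all points are $\rho$-regular. For the other indices $D(y_j,y_{j+1})=R$. The distances from $o$ to $y_1$, and from the last $y_j$ to $x_*$, are at most $2R$. Each of these gaps costs at most $R^2$. Thus, for large $L$,
\[
d(o,x_*)\le\frac{\Delta}{R}\big((c+\eps)R+30\rho^5\big)+(2R^4+2)R^2\le(c+2\eps)\Delta.\qedhere
\]
\end{proof}

\begin{proposition}\label{pro:lower}
Let $(\rho,m,R,b,Q,M)$ be admissible with $M\ge4$, and let $M^{10}R\le L\le M^{12}R$. On $\{L\le\Delta\le2L\}$, outside of a set of $\bN$-measure at most $Ce^{-M/C}$, every $(\rho,m)$-path from $o$ to $x_*$ costs at least $(1-1/M)Q\Delta/R$.
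\end{proposition}
\begin{proof}
We may assume that $M$ is large. Only indices $1\le j\le2M^{12}$ matter, and all events below are contained in $\{Z_R>0\}$, which has measure at most $3/2$.

If $Z_{jR}>M^{25}R^2$, then $Z_{jR}>ML^2$. By (P4) and~\eqref{eq:hit}, the conditional probability of $\Delta\le2L$ is then at most $e^{-3M/8}$. So we may assume that this happens for no $j$. By Lemma~\ref{le:thin}, we may assume that $0<Z_{jR}\le M^4R^2$ for at most $M^3$ indices.

Let $E_j$ be the event that $M^4R^2<Z_{jR}\le M^{25}R^2$ and the sphere has a crossing of layer $j$ of cost at most $Q$. It belongs to $\cF_{(j+1)R}$. To bound its conditional probability given $\cF_{jR}$, consider the half-planes $\cH^{jR,u}$ with $u\in R^2\mathbb{Z}\cap[0,Z_{jR})$. There are at most $M^{25}$ of them, and in one of them the crossing starts at a position in $[0,R^2]$. Suppose that the conclusion of Lemma~\ref{le:comp} holds there with $r=2MR$ and $\lambda=M$. If the first $i$ points of the crossing lie in $U(r)$, then the distances to the next point from its at most $m$ immediate predecessors are the same in the half-plane. As in~\eqref{eq:diam}, this next point is then within distance $MR<r$ of the start in the half-plane, so it lies in $U(r)$ too. By induction, the crossing is an $(R,b)$-crossing of the half-plane with the same cost. Hence
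\[
\bN(E_j\mid\cF_{jR})\le M^{25}\big(M^{-100}+Ce^{-M/C}\big)\le M^{-70}.
\]
So the event that $M$ or more of the $E_j$ occur has measure at most $\frac32(2M^{12}M^{-70})^M$.

A $(\rho,m)$-path from $o$ to $x_*$ crosses the layers $1,\ldots,\lfloor\Delta/R\rfloor-1$. Outside of the exceptional events, at least $\Delta/R-2-M^3-M\ge(1-1/M)\Delta/R$ of these crossings cost more than $Q$.
\end{proof}

We apply Proposition~\ref{pro:lower} to the sequences~\eqref{eq:rec} in the following way. Suppose that $R_0\le\sqrt L$ and $M_0^{10}R_0\le L$. Let $k$ be the largest index with $M_k^{10}R_k\le L$. Then $L<M_{k+1}^{10}R_{k+1}\le M_k^{12}R_k\le M_k^{32}\sqrt L$ by~\eqref{eq:recb}. Thus
\begin{equation}\label{eq:choice}
M_k^{10}R_k\le L\le M_k^{12}R_k,\qquad M_k\ge L^{1/64},
\end{equation}
and the exceptional set in Proposition~\ref{pro:lower} is negligible in $L$.

\subsection{From two points to all pairs}

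\begin{lemma}\label{le:pairs}
Let $0\le\alpha\le\beta<\infty$, and suppose that
\[
\bN\big(L\le\Delta\le2L,\ d(o,x_*)\notin[\alpha\Delta,\beta\Delta]\big)
\]
is negligible in $L$. Then on $\{\sigma\ge L\}$, outside of an event negligible in $L$,
\[
\alpha D(x,y)-\sqrt L\le d(x,y)\le\beta D(x,y)+\sqrt L\qquad\text{whenever }D(x,y)\ge L.
\]
\end{lemma}
\begin{proof}
As in Lemma~\ref{le:reg}, it suffices to work on $\{L\le\sigma\le L^K\}$ for fixed $K$. Call a pair $(x,y)$ bad if $D(x,y)\ge L/2$ and $d(x,y)/D(x,y)\notin[\alpha,\beta]$. Summing over dyadic values of $\Delta$, the event that $(o,x_*)$ is bad is negligible. Let $\Pi'$ be a conditionally independent copy of $\Pi$. By (P2), the integral over $\{\sigma\le L^K\}$ of the number of bad pairs in $\Pi'$ is at most $L^{2K}\bN((o,x_*)\text{ is bad})$. So we may assume that $\Pi'$ contains no bad pair.

Let $\rho=L^{1/20}$. By Lemma~\ref{le:reg}, applied to $\Pi$ and to $\Pi'$, we may assume that for each $x$ there is $x'\in\Pi'$ with $D(x,x')\le\rho$ and $d(x,x')\le\rho^5$. The claim follows from the triangle inequality, since $2\rho^5+2\beta\rho\le\sqrt L$ for large $L$.
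\end{proof}

\begin{proposition}\label{pro:two}
We have $c>0$. For each $\eps>0$,
\[
\bN\big(L\le\Delta\le2L,\ |d(o,x_*)-c\Delta|>\eps\Delta\big)
\]
is negligible in $L$.
\end{proposition}
\begin{proof}
\emph{First run.} Take $\iota=1$, fix the sequences from Proposition~\ref{pro:first}, and choose $k$ as in~\eqref{eq:choice}. By Lemma~\ref{le:reg} with $\rho=L^{1/64}\le M_k$, on $\{\Delta\ge L\}$ we may assume that every linked sequence is an $(M_k,1)$-path. Set $\alpha=\pi(M_0)/(2R_0)>0$. By Proposition~\ref{pro:lower} and~\eqref{eq:recb},
\[
\bN\big(L\le\Delta\le2L,\ d(o,x_*)<\alpha\Delta\big)
\]
is negligible. This remains true for general weights, since they are at least $1$. As $\bN(L\le\Delta\le2L)=9/(8L^2)$ is not negligible, Proposition~\ref{pro:upper} forces $c\ge\alpha$.

\emph{Second run.} Let $\rho=L^{1/4}$ and $m=\lfloor\alpha\rho\rfloor$. By the first run and Proposition~\ref{pro:upper}, Lemma~\ref{le:pairs} applies to $\iota=1$. We use it with $2\rho$ in place of $L$, together with~\eqref{eq:small}. On $\{\Delta\ge L\}$, outside of a negligible event, it follows that joining two points at distance at least $2\rho$ takes at least $2\alpha\rho-\sqrt{2\rho}>m$ links. By Lemma~\ref{le:reg} we may also assume that all links are $\rho$-links. Then every linked sequence of the sphere is a $(\rho,m)$-path. This property does not involve the weights.

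We return to general weights. Let $0<\eps<\min(c,1)$, and start~\eqref{eq:rec} afresh with
\[
R_0=\sqrt L=\rho^2,\qquad b_0=5\rho,\qquad Q_0=(c-\eps)R_0.
\]
For $M_0$ we take a large constant satisfying $\pi(M_0)\ge1-\eps$ and $M_0\ge4c/\alpha+1$. For large $L$ and all $k$,
\[
2\rho\lceil Q_k/m\rceil\le2\rho cR_k/m+2\rho\le(4c/\alpha+1)R_k\le M_kR_k.
\]
By Proposition~\ref{pro:base} and $q_{\rho,m}\le q_{\rho,1}$, the tuple $(\rho,m,R_0,b_0,Q_0,M_0)$ is admissible for large $L$. By Lemma~\ref{le:step}, so is $(\rho,m,R_k,b_k,Q_k,M_k)$ for every $k$. Choose $k$ as in~\eqref{eq:choice}. By Proposition~\ref{pro:lower} and~\eqref{eq:recb}, on $\{L\le\Delta\le2L\}$ and outside of a negligible event,
\[
d(o,x_*)\ge(1-L^{-1/64})(1-\eps)(c-\eps)\Delta.
\]
Since $\eps$ was arbitrary, this and Proposition~\ref{pro:upper} complete the proof.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{te:main}]
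We may assume $\delta<1$. Let $L=n^{\delta/3}$. By Proposition~\ref{pro:two} and Lemma~\ref{le:pairs}, on $\{\sigma\ge L\}$ and outside of an event negligible in $n$,
\begin{equation}\label{eq:final}
|d(x,y)-cD(x,y)|\le\tfrac{\eps}{2}D(x,y)+n^\delta
\end{equation}
whenever $D(x,y)\ge L$. By Lemma~\ref{le:reg} with $\rho=L^{1/20}$, we may also assume that $d(x,y)\le L^2$ whenever $D(x,y)<L$. Then~\eqref{eq:final} holds for all pairs.

By~\eqref{eq:hit} and Stirling's formula, the event $\{n\le\sigma\le n+1,\ \#\Pi=n\}$ has $\bN$-measure at least $n^{-2}/C$. So the exceptional event remains negligible after conditioning on it. Under this conditioning, dividing distances by $\sigma^{1/4}$ and volumes by $\sigma$ yields $\bM$ with $n$ independent uniform nuclei. This rescaling does not affect $d$, and $\sigma^{1/4}=(1+O(1/n))n^{1/4}$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:ghp}]
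By Theorem~\ref{te:main} and the Borel--Cantelli lemma, almost surely the rescaled graph distance differs from $D$ by $o(1)$, uniformly on $\{X_1,\ldots,X_n\}$. Almost surely, the uniform measure on this set converges weakly to $\mu$. Since $\mu$ has full support, the set converges to $\bM$ in the Hausdorff metric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{te:plane}]
By scale invariance of the plane we may take $r=1$ and let the intensity $\lambda$ of the nuclei tend to infinity. We then have to show that $\lambda^{-1/4}d\to cD$ in probability, uniformly on $B_1$.

Let $\delta>0$. By~\cite[Prop.~4]{CLG14}, the plane can be coupled with a Brownian sphere of large fixed volume so that, with probability at least $1-\delta$, the balls of radius $10$ around the roots are isometric. The isometry comes from identifying the coding functions near time $0$, and so it preserves volume; see also~\cite[App.~A.2]{BM}. On this event we use the same nuclei and weights in both balls.

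With probability tending to $1$, each point of $B_9$ is within distance $1/4$ of a nucleus. A cell contains the geodesics from its nucleus to its points. Hence the cells meeting $B_7$ are contained in $B_8$, and they are the same in both spaces. By Theorem~\ref{te:main}, $\lambda^{-1/4}d\to cD$ uniformly on the sphere, in probability. So in the sphere any two points of $B_1$ are joined at cost at most $(2c+o(1))\lambda^{1/4}$. In either space, a linked sequence that starts in $B_1$ has cost at least $(6c-o(1))\lambda^{1/4}$ by the time it first leaves $B_7$. As $c>0$, the two versions of $d$ agree on $B_1$ with probability at least $1-\delta-o(1)$. Since $\delta$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
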